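\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\eps{\varepsilon}
\def\Id{\mathrm{Id}}
\def\conv{\mathrm{conv}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{$2n$ Minkowski symmetrizations are sufficient, and asymptotically
necessary, for rounding a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $2n-1$ Minkowski symmetrizations bring any convex body in
$\RR^n$ within a factor $1+O(\log n/\sqrt n)$ of a Euclidean ball, and that
some bodies need $(2-o(1))n$ symmetrizations to come within a factor
$1+o(1)$. This replaces the coefficient $5$ in a theorem of Klartag by its
optimal value. For a bounded factor, $n+n^\alpha$ symmetrizations are enough
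for every fixed $\alpha>0$, while $n+n^{o(1)}$ are not. For arbitrary
accuracy $\eps$ we obtain the bound $Cn(1+\log(1/\eps)/\log n)$.
\end{abstract}

\section{Introduction}

Write $D$ for the Euclidean unit ball of $\RR^n$, $n\ge2$, and $\sigma$ for
the uniform probability measure on $S^{n-1}$. A unit vector $u$ determines
the reflection $\pi_u$ in the hyperplane $u^\perp$, and the Minkowski
symmetrization $K\mapsto\frac12(K+\pi_uK)$ of compact convex sets. This
operation replaces the support function
$h_K(x)=\max_{y\in K}\langle x,y\rangle$ by $\frac12(h_K+h_K\circ\pi_u)$, so it
does not change $M^*(K)=\int h_K\,d\sigma$. Let $N(n,\eps)$ be the least
$m$ such that every convex body $K\subset\RR^n$ can be turned, by at most
$m$ symmetrizations, into a body $\tilde K$ with
$$(1-\eps)M^*(K)D\subset\tilde K\subset(1+\eps)M^*(K)D .$$

Bourgain, Lindenstrauss and Milman \cite{BLM} used independent random
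directions to show that $N(n,\eps)\le Cn\log n+C(\eps)n$ for large $n$.
Klartag showed that such directions cannot avoid the logarithm \cite{K1}. He
then removed it by symmetrizing along whole orthonormal bases \cite{K2},
obtaining $N(n,\eps)\le 5n-4$ for $\eps=C\log\log n/\sqrt{\log n}$. In
\cite{K3} he proved $N(n,\eps)\le Cn\log(1/\eps)$ for all $\eps<1/2$. To our
knowledge these are the best previous upper bounds. In terms of the dimension,
the lower bound recorded in \cite{K3} is $n-1$, the number of steps a segment
needs to acquire an interior.

\medskip We show that the correct coefficient is $2$. For
$C\log n/\sqrt n\le\eps\le1/2$,
\begin{equation}\label{main}
\Big(2-\frac{C}{\log(1/\eps)}\Big)\,n\ \le\ N(n,\eps)\ \le\ 2n-1 .
\end{equation}
The upper bound is attained with high probability by two random bases
(Theorem \ref{two}). The lower bound allows the directions to be chosen in
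any way, with full knowledge of the body (Theorem \ref{low}).

\medskip The answer changes if one only asks for a body at bounded distance
from a ball. Then $n+n^\alpha$ symmetrizations suffice for any fixed
$\alpha>0$, with a distance depending only on $\alpha$ (Theorem \ref{iso}),
but $n+n^{o(1)}$ do not (Theorem \ref{isolow}). At the other end of the
scale, Theorem \ref{fine} gives
$$N(n,\eps)\le Cn\Big(1+\frac{\log(1/\eps)}{\log n}\Big)\qquad(0<\eps<1/2),$$
which gains a factor $\log n$ over \cite{K3} when $\eps\le1/n$. We do not
claim that this last bound is sharp, and we do not determine the order of
$2n-N(n,\eps)$ in (\ref{main}).

\medskip The use of random bases comes from \cite{K2}. The new ingredient in
the upper bounds is a sharp estimate for the effect of a single basis on an
arbitrary Lipschitz function. The lower bounds come from expanding a
random product of reflections in the signs which define it. With
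substantially fewer than $2n$ factors, the constant and linear terms of this
expansion cannot both be small, and a suitable body detects them.

\medskip Throughout, $c,C,c_0,c_1,C_1$ are positive universal constants, and
$c,C$ may change from line to line. The $\xi_i$ are independent uniform signs,
independent of everything else. We put $r(K)=\max_{y\in K}|y|=\max_{S^{n-1}}h_K$,
which is the Lipschitz constant of $h_K$.

\section{First Step: One Random Basis}

Let $U\in O(n)$ have columns $u_1,\dots,u_n$. Symmetrizing with respect to
all of them acts on functions by
$$S_Uf(x)=\EE_\xi f\Big(\sum_i\xi_i\langle x,u_i\rangle u_i\Big).$$
Since $S_U$ annihilates linear functions, the resulting body is the same for
all translates of $K$. A random basis is always Haar distributed.

\begin{proposition}\label{one}
Let $f:S^{n-1}\to\RR$ be $L$-Lipschitz and let $U$ be random. With
probability at least $1-n^{-11}$,
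$$\Big\|S_Uf-\int f\,d\sigma\Big\|_\infty\le CL\sqrt{\frac{\log n}{n}} .$$
\end{proposition}

If $0\in K$, then $K$ contains a segment of length $r(K)$, and so
$r(K)\le C\sqrt n\,M^*(K)$. Translating $K$ and taking $f=h_K$ gives:

\begin{corollary}\label{radius}
Let $K'$ be obtained from a convex body $K\subset\RR^n$ by symmetrizing with
respect to a random basis. With probability at least $1-n^{-11}$ we have
$r(K')\le C\sqrt{\log n}\,M^*(K)$.
\end{corollary}

We use two standard facts. The first is concentration on the orthogonal group
\cite{GM}: if $F$ is $L$-Lipschitz on $SO(d)$ for the Hilbert--Schmidt
distance, then
\begin{equation}\label{conc}
\PP\{|F-\EE F|>t\}\le Ce^{-cdt^2/L^2}.
\end{equation}
The same holds on $O(d)$ if $F$ is unaffected by changing the sign of a
column, as will be the case below. The second is the transportation inequality
on the sphere \cite{OV}. Let $W_2(\mu,\nu)^2$ be the minimum of $\EE|Y-Y'|^2$
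over all couplings $Y\sim\mu$, $Y'\sim\nu$, and let $\sigma_H$ be the uniform
probability measure on the unit sphere of a subspace $H$. If $\dim H=d\ge3$
and $\rho$ is a probability density with respect to $\sigma_H$, then
\begin{equation}\label{T2}
W_2(\rho\sigma_H,\sigma_H)^2\le\frac{2}{d-2}\int\rho\log\rho\,d\sigma_H .
\end{equation}

The proposition is trivial for bounded $n$, so assume $n\ge20$. Put
$m=\lfloor n/10\rfloor$ and
$$X=\{x\in S^{n-1}:\ x_i\ge0\text{ and }n^2x_i^2\in\mathbb Z\text{ for all }i\}.$$
For $x\in X$ list the indices so that $x_{i_1}\ge\dots\ge x_{i_n}$, breaking
ties by a fixed rule. Define
$$Y(U,x)=\sum_{k\le m}\xi_kx_{i_k}u_{i_k}
+\Big(1-\sum_{k\le m}x_{i_k}^2\Big)^{1/2}\theta ,$$
where, given $U$ and $x$, the vector $\theta$ is uniform on the unit sphere of
$\{u_{i_1},\dots,u_{i_m}\}^\perp$. For fixed $x$ and random $U$, the law of
$Y(U,x)$ is $\sigma$. The following lemma, proved at the end of the section,
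says that little changes if $x$ is chosen after seeing $U$.

\begin{lemma}\label{coupling}
For every measurable map $x:O(n)\to X$, the law $\mu$ of $Y(U,x(U))$ satisfies
$W_2(\mu,\sigma)^2\le80\,(\log n)/n$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{one}]
Assume $L=1$ and $\int f\,d\sigma=0$, and set
$F(U,x)=\EE_\xi f(\sum_i\xi_ix_iu_i)$. Then $S_Uf(Ux)=F(U,x)$. This function
is $1$-Lipschitz in $x$ and depends only on the numbers $|x_i|$. By
orthogonality of the signs,
\begin{equation}\label{lip}
|F(U,x)-F(U',x)|\le\Big(\sum_ix_i^2|u_i-u_i'|^2\Big)^{1/2}.
\end{equation}
Given a unit vector $x$ with non-negative coordinates, round each $n^2x_i^2$ up
or down while keeping the sum. This produces $x'\in X$ with
$|x-x'|^2\le\sum_i|x_i^2-x_i'^2|\le1/n$.

Fix $x\in X$ and condition on $u_{i_1},\dots,u_{i_m}$. The other columns form a
random basis of the orthogonal complement, so the conditional expectation of
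$F(U,x)$ is $G(U,x)=\EE_{\xi,\theta}f(Y(U,x))$. Since $x_{i_k}^2\le10/n$ for
$k>m$, (\ref{lip}) and (\ref{conc}) on $O(n-m)$ give
$$\PP\{|F(U,x)-G(U,x)|>t\}\le Ce^{-cn^2t^2}.$$
As $\#X\le(n^2+1)^n$, it follows that
$\EE\max_X|F-G|\le C\sqrt{(\log n)/n}$.

Now let $x(U)$ maximize $G(U,\cdot)$ on $X$. By Lemma \ref{coupling},
$$\EE\max_XG=\int f\,d\mu\le W_2(\mu,\sigma)\le C\sqrt{(\log n)/n}.$$
Altogether $\EE\max_{x\in S^{n-1}}F(U,x)\le C\sqrt{(\log n)/n}$. By
(\ref{lip}) this maximum is a $1$-Lipschitz function of $U$. So by
(\ref{conc}) it is at most $C\sqrt{(\log n)/n}$, with a larger $C$, outside
an event of probability $\frac12n^{-11}$. The same applies to $-f$.
\end{proof}

\emph{Remark.} The estimate is sharp. For $f(x)=|x_1|$ we have
$S_Uf(u_i)=|\langle u_i,e_1\rangle|$, and the largest of these numbers is
typically of order $\sqrt{(\log n)/n}$, whereas $\int f\,d\sigma\le1/\sqrt n$.

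\medskip The proof of the lemma uses the step-by-step coupling of Marton
\cite{M} and Talagrand \cite{T}. Measuring the bias of a choice by the
information it carries is also a known principle; see \cite{RZ}. The point
here is to expose the columns in order of decreasing coefficients, so that the
first $k$ columns are affected by only $O(k\log n)$ bits.

\begin{proof}[Proof of Lemma \ref{coupling}]
For $x=x(U)$ and $k\le m$ put $s_k=x_{i_k}$, $v_k=u_{i_k}$ and
$\lambda_k=(i_k,s_k)$. Each label $\lambda_k$ takes at most $n(n^2+1)$ values.
Write $H_k=\{v_1,\dots,v_{k-1}\}^\perp$. The weights $t_k=s_k^2+1/m$ are
non-increasing and have sum at most $2$, and $t_k$ is determined by $\lambda_k$.

\smallskip\emph{Entropy.} Any $k$ prescribed columns of $U$ form a uniformly
distributed orthonormal $k$-frame. Hence $(\lambda_j,v_j)_{j\le k}$ has a
density $p_k\le1$ with respect to the product of counting measure on labels
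and the uniform probability measure on frames. Let $q_k$ be the conditional
probability of the observed label $\lambda_k$ given $(\lambda_j,v_j)_{j<k}$.
Let $\rho_k$ be the conditional density of $v_k$ with respect to
$\sigma_{H_k}$, given $(\lambda_j,v_j)_{j<k}$ and $\lambda_k$. At the observed
point, $p_k=\prod_{j\le k}q_j\rho_j(v_j)$. Summation by parts, with
$t_{m+1}=0$, gives
$$\sum_{k\le m}t_k\log\big(q_k\rho_k(v_k)\big)
=\sum_{k\le m}(t_k-t_{k+1})\log p_k\le0 .$$
Thus $\sum_kt_k\log\rho_k(v_k)\le2\log\sum_kq_k^{-1}$. The terms on the left
have integrable negative parts, because $\EE\rho_k(v_k)^{-1}\le1$. Also
$\EE q_k^{-1}\le n(n^2+1)$. With
$\mathcal E_k=\int\rho_k\log\rho_k\,d\sigma_{H_k}$, Jensen's inequality gives
\begin{equation}\label{entropy}
\EE\sum_{k\le m}t_k\mathcal E_k\le2\log\big(mn(n^2+1)\big)\le8\log n .
\end{equation}

\emph{Coupling.} We construct orthonormal vectors $w_1,\dots,w_m$ recursively.
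Write $H_k'=\{w_1,\dots,w_{k-1}\}^\perp$ and $\Delta_k=|v_k-w_k|^2$. Given
$(\lambda_j,v_j,w_j)_{j<k}$ and $\lambda_k$, choose measurably an optimal
coupling of $\rho_k\sigma_{H_k}$ with $\sigma_{H_k'}$. Using fresh randomness,
draw $w_k$ from its conditional law given $v_k$ in this coupling. The earlier
$w_j$ are functions of $(\lambda_j,v_j)_{j<k}$ and of variables independent of
$U$, so conditioning on them leaves the law $\rho_k\sigma_{H_k}$ of $v_k$
unchanged. Therefore, given $(\lambda_j,v_j,w_j)_{j<k}$ and $\lambda_k$, the
vector $w_k$ has law $\sigma_{H_k'}$.

Let $\phi_1,\dots,\phi_d\in[0,\pi/2]$ be the principal angles between $H_k$ and
$H_k'$, where $d=n-k+1$. Then
$\sum_i\sin^2\phi_i=\sum_{j<k}|P_{H_k}w_j|^2\le\sum_{j<k}\Delta_j$, where $P_H$
denotes orthogonal projection onto $H$. The isometry matching the principal
vectors shows that
\begin{equation}\label{angles}
W_2(\sigma_{H_k},\sigma_{H_k'})^2\le\frac1d\sum_i(2-2\cos\phi_i)
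\le\frac{2}{n-k+1}\sum_{j<k}\Delta_j .
\end{equation}
By (\ref{T2}), (\ref{angles}) and the triangle inequality, the conditional
expectation of $\Delta_k$ is at most
$\frac5n(\mathcal E_k+\sum_{j<k}\Delta_j)$. Put $Q=\EE\sum_kt_k\Delta_k$.
Since the weights are non-increasing, (\ref{entropy}) yields
$$Q\le\frac{40\log n}{n}+\frac{5m}{n}\,Q,\qquad\text{and so}\qquad
Q\le\frac{80\log n}{n}.$$

Finally, given $U$ and the $w_k$, let $(\theta,\theta')$ be an optimal coupling
of $\sigma_{H_{m+1}}$ and $\sigma_{H_{m+1}'}$. By (\ref{angles}) its cost is at
most $\frac1m\sum_k\Delta_k$. Set $r_k=(1-\sum_{j\le k}s_j^2)^{1/2}$ and
$$Y=\sum_{j\le m}\xi_js_jv_j+r_m\theta,\qquad
Y_k'=\sum_{k<j\le m}\xi_js_jw_j+r_m\theta' .$$
Then $Y$ has law $\mu$, and averaging over the signs gives
$\EE|Y-Y_0'|^2\le Q$.

It remains to see that $Y_0'$ has law $\sigma$. We claim that, given
$(\lambda_j,v_j,w_j,\xi_j)_{j\le k}$, the vector $Y_k'$ is uniform on the sphere
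of radius $r_k$ in $H_{k+1}'$. This is clear for $k=m$. Suppose it holds for
$k$, and condition on $\lambda_k$ and the data with index less than $k$. Then
$w_k$ is uniform on the unit sphere of $H_k'$, and given $w_k$ and $\xi_k$, the
vector $Y_k'$ is uniform on the sphere of radius $r_k$ in
$H_k'\cap w_k^\perp$. So $Y_{k-1}'=\xi_ks_kw_k+Y_k'$ has a rotation invariant
law in $H_k'$. Its length is $r_{k-1}$, whatever the value of $\lambda_k$.
This proves the claim for $k-1$, and hence for $k=0$.
\end{proof}

\section{Second Step: Two Ways to Complete the Process}

A random basis makes a body nearly round as soon as $r(K)/M^*(K)$ is much
smaller than $\sqrt{n/\log n}$. This ratio can be reduced beforehand by another
full basis. It can also be brought down to the critical order by a basis of a
small subspace. These two preparations give the following theorems.

\begin{theorem}\label{two}
Let $K\subset\RR^n$ be a convex body, and let $\{u_i\}$ and $\{v_i\}$ be
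independent random bases. Let $\tilde K$ be obtained by symmetrizing with
respect to $u_1,\dots,u_n,v_1,\dots,v_{n-1}$. With probability at least
$1-n^{-10}$,
$$|h_{\tilde K}(x)-M^*(K)|\le C\,\frac{\log n}{\sqrt n}\,M^*(K)
\qquad\text{for all }x\in S^{n-1}.$$
\end{theorem}

\begin{theorem}\label{iso}
Let $0<\alpha<1$ and $n\ge n_0(\alpha)$. Every convex body $K\subset\RR^n$ can
be turned by at most $n+n^\alpha$ symmetrizations into a body $\tilde K$ with
$$c\sqrt\alpha\,M^*(K)D\subset\tilde K\subset\frac{C}{\sqrt\alpha}\,M^*(K)D .$$
\end{theorem}

\begin{proof}[Proof of Theorem \ref{two}]
Apply Corollary \ref{radius} to the first basis, and then Proposition
\ref{one}, with $L=C\sqrt{\log n}\,M^*(K)$, to the second. This gives the
estimate when $v_n$ is used as well. But $\tilde K$ is invariant under $-\Id$
and under $\pi_{v_1},\dots,\pi_{v_{n-1}}$, hence under $\pi_{v_n}$. So, as
observed in \cite{K2}, the last vector can be omitted.
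\end{proof}

\begin{proof}[Proof of Theorem \ref{iso}]
The process will end with a full basis, so we may assume $0\in K$. Put
$k=\lfloor n^\alpha\rfloor$. For $j=1,\dots,k$ let $y_j$ be a point of $K$
farthest from the linear span of $y_1,\dots,y_{j-1}$. Let $E$ be the span of
all $k$ points, and set $A=P_EK$ and $B=P_{E^\perp}K$. Denote by $M,M_A,M_B$
the values of $M^*$ on $K,A,B$, all computed in $\RR^n$. The points $y_j$ lie
in $A$ and their mutual distances are at least $r(B)$. By Sudakov's minoration
\cite[Chapter 3]{LT},
$$r(B)\sqrt{\log k}\le C\sqrt n\,M_A .$$
Computed inside $E$, the value of $M^*(A)$ is at most $C\sqrt{n/k}\,M_A$. So
Corollary \ref{radius} provides an orthonormal basis of $E$ which symmetrizes
$A$ into a set $A'$ with
$$r(A')\le C\sqrt{(n\log k)/k}\;M_A .$$

Apply these $k$ symmetrizations to $K$. The projections of the new body $K'$
onto $E$ and $E^\perp$ are $A'$ and $B$. Moreover, $h_{K'}$ is unchanged when
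the $E$-component of its argument changes sign. By convexity,
$$h_B\le h_{K'}\le h_{A'}+h_B,\qquad
h_{A'}(x)\le\tfrac12\big(h_{K'}(x)+h_{K'}(-x)\big).$$
In particular $\max(M_A,M_B)\le M\le M_A+M_B$. By Proposition \ref{one} there
is, for large $n$, a basis $U$ of $\RR^n$ such that on the sphere
$$|S_Uh_{A'}-M_A|\le\tfrac12M_A,\qquad|S_Uh_B-M_B|\le C_1\alpha^{-1/2}M_A .$$
The function $\tilde h=S_Uh_{K'}$ lies between the maximum and the sum of
$S_Uh_{A'}$ and $S_Uh_B$. Hence $\tilde h\le C\alpha^{-1/2}M$. Also
$M_A\le2\tilde h$ and $M_B\le\tilde h+C_1\alpha^{-1/2}M_A$, so
$M\le(3+2C_1\alpha^{-1/2})\tilde h$.
\end{proof}

\section{Third Step: Lower Bounds}

This section shows that neither process can be shortened substantially. No
orthogonality or randomness of the directions is assumed.

\begin{theorem}\label{low}
For every $n$ there is a centrally symmetric convex body $K\subset\RR^n$ with
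the following property. If $1/n\le\eps\le1/2$, and $m$ symmetrizations turn
$K$ into a subset of $(1+\eps)M^*(K)D$, then
$$m\ge\Big(2-\frac{C}{\log(1/\eps)}\Big)\,n .$$
\end{theorem}

\begin{theorem}\label{isolow}
Let $\Lambda\ge1$, $\alpha=\exp(-e^{C\Lambda^2})$ and $n\ge n_0(\Lambda)$. There
is a centrally symmetric convex body $K\subset\RR^n$ which no sequence of at
most $n+n^\alpha$ symmetrizations turns into a subset of $\Lambda M^*(K)D$.
\end{theorem}

Suppose $\tilde K$ arises from $K$ by symmetrizing with respect to
$u_1,\dots,u_m$, in this order. Write $h=h_K$ and $P_i=\Id-u_iu_i^t$. Then
$$h_{\tilde K}(x)=\EE\,h(Rx),\qquad
R=(P_1+\xi_1u_1u_1^t)\cdots(P_m+\xi_mu_mu_m^t).$$
Define
$$T=P_1\cdots P_m,\quad a_i=P_1\cdots P_{i-1}u_i,\quad
b_i=P_m\cdots P_{i+1}u_i,\quad z_i=|b_i|\,a_i .$$
These vectors have length at most $1$, and $\EE R=T$, $\EE\,\xi_iR=a_ib_i^t$.
Substituting $u_iu_i^t=\Id-P_i$ gives two telescoping sums, familiar from the
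Kaczmarz algorithm (see \cite{KM}):
\begin{equation}\label{tele}
\sum_ia_ia_i^t=\Id-TT^t,\qquad\sum_ib_ib_i^t=\Id-T^tT .
\end{equation}
With $\tau=\|T\|_{HS}^2$ it follows that
\begin{equation}\label{bessel}
\sum_iz_iz_i^t\le\Id,\qquad\sum_i(1-|b_i|^2)=m-n+\tau .
\end{equation}
For any subspace $F$ we have $|P_Fz_i|^2\ge|P_Fa_i|^2-(1-|b_i|^2)$. Therefore
\begin{equation}\label{mass}
\sum_i|P_Fz_i|^2\ge\dim F+n-m-2\tau .
\end{equation}
For $F=\RR^n$ the right side is $2n-m-2\tau$. This is the source of the
number $2n$.

\medskip We need two lemmas, whose proofs are postponed. The first says that a
bound on $\tilde K$ controls signed sums of a few well-chosen $z_i$. The second
supplies a fixed small set of vectors on which such sums can be tested.

\begin{lemma}\label{extract}
Let $n$ be large, $K=-K\supset D$ and $\tilde K\subset\Lambda D$.
\begin{enumerate}
\item[(i)] We have $h(Tx)\le\Lambda|x|$ for all $x$, and $h(z_i)\le\Lambda$ for
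all $i$.
\item[(ii)] Let $1\le l\le\log n$, and let $A_1,\dots,A_l$ be subsets of
$\{i:|b_i|\ge1/\log n\}$ with at least $\sqrt n$ elements each. Then there are
$i_j\in A_j$ such that $W=l^{-1/2}\sum_{j\le l}\xi_jz_{i_j}$ satisfies
$$\EE\max\{1,h(W)\}\le(1+n^{-1/6})\Lambda .$$
\end{enumerate}
\end{lemma}

\begin{lemma}\label{test}
For large $d$, the unit ball of $\RR^d$ contains a set $Y_d$ of at most $d^4$
points with the following property. Let $l<d^{1/10}$, and let
$\nu_1,\dots,\nu_l$ be probability measures on $S^{d-1}$ with
$\int zz^t\,d\nu_j(z)\le d^{-1/2}\Id$. Then some $y\in Y_d$ satisfies
$$\nu_j\Big\{z:\langle y,z\rangle\ge c_0\sqrt{(\log d)/d}\Big\}\ge
\tfrac12d^{-1/10}\qquad\text{for all }j\le l.$$
\end{lemma}

Regard $\RR^d$ as the span of the first $d$ standard basis vectors $e_i$ of
$\RR^n$. Put $L_d=\sqrt{n/(12\log d)}$ and $c_1=c_0/\sqrt{96}$. The cap estimate
$\sigma\{x_1>t\}\le e^{-nt^2/2}$ shows that for $y\in D$,
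\begin{equation}\label{spike}
\int\big(L_d|\langle y,x\rangle|-1\big)_+\,d\sigma(x)
\le\int_1^\infty2d^{-6t^2}dt\le d^{-6}.
\end{equation}
Both bodies below contain the points $\pm L_ne_i$. If
$\tilde K\subset\Lambda D$, then by Lemma \ref{extract}(i) each row of $T$ has
length at most $\Lambda/L_n$, and so
\begin{equation}\label{tau}
\tau\le12\Lambda^2\log n .
\end{equation}

\begin{proof}[Proof of Theorem \ref{low}]
By enlarging $C$ we may assume that $\eps$ is below a small universal
constant, so that $n\ge1/\eps$ is large. Let
$$K=\conv\big(D\cup\pm L_nY_n\cup\{\pm L_ne_i\}_{i\le n}\big).$$
By (\ref{spike}), $M^*(K)\le1+2n^{-2}$. Hence $\tilde K\subset\Lambda D$ with
$\Lambda=1+2\eps$. Write $m=(2-\delta)n$. If $\delta\le1/\log n$ there is
nothing to prove, so suppose $\delta>1/\log n$.

By (\ref{mass}) and (\ref{tau}), $\sum_i|z_i|^2\ge\delta n/2$. As $m\le2n$, the
set $A=\{i:|z_i|^2\ge\delta/8\}$ has at least $\delta n/4$ elements. On $A$ we
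have $|b_i|\ge|z_i|\ge1/\log n$. Let $\nu$ be the law of $z_i/|z_i|$ for $i$
uniform in $A$. By (\ref{bessel}),
$$\int zz^t\,d\nu\le\frac{32}{\delta^2n}\,\Id\le n^{-1/2}\Id .$$
Lemma \ref{test} gives $y\in Y_n$ and $A'\subset A$, with
$\#A'\ge\delta n^{9/10}/8\ge\sqrt n$, such that
$\langle L_ny,z_i\rangle\ge c_1\sqrt\delta$ for all $i\in A'$.

Apply Lemma \ref{extract}(ii) with $l=\lfloor\frac1{10}\log_2(1/\eps)\rfloor$
and $A_1=\dots=A_l=A'$. With probability $2^{-l}\ge\eps^{1/10}$ all signs are
positive, and then $h(W)\ge\langle L_ny,W\rangle\ge c_1\sqrt{\delta l}$. If
$c_1\sqrt{\delta l}\ge2$, we would get
$$1+\eps^{1/10}\le\EE\max\{1,h(W)\}\le(1+\eps^{1/6})(1+2\eps),$$
which is false for small $\eps$. Therefore
$\delta<4/(c_1^2l)\le C/\log(1/\eps)$.
\end{proof}

In this proof a single pattern of signs made $h(W)$ large. For the next theorem
every pattern has to do so. We assign to each pattern a test set in a different
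dimension.

\begin{proof}[Proof of Theorem \ref{isolow}]
After doubling $\Lambda$, it suffices to construct $K$ with $M^*(K)\le2$ for
which $\tilde K\subset\Lambda D$ is impossible. Put
$$l=\lceil5\Lambda^2/c_1^2\rceil,\qquad k=\lceil12\Lambda^22^l\rceil,\qquad
d_s=\lfloor n^{2^{s-k}}\rfloor\quad(1\le s\le k).$$
For a suitable $C$ we have $\alpha\le2^{-k}$, and so $n^\alpha=o(d_1)$. Here and
below $\Lambda$ is fixed and $n\to\infty$. Let $Q_s$ be the orthogonal
projection onto $\RR^{d_s}$, and define
$$K=\conv\Big(\{\pm L_ne_i\}_{i\le n}\ \cup\ \bigcup_{s\le k}\pm L_{d_s}Y_{d_s}
\ \cup\ \bigcup_{s\le k}\sqrt{n/d_s}\;Q_sD\Big).$$
Since $d_k=n$, we have $K\supset D$. Under $\sigma$, the function
$\frac n{d_s}|Q_sx|^2$ has mean $1$ and variance at most $2/d_s$. Together with
(\ref{spike}), this gives $M^*(K)=1+o(1)$. Suppose that $m\le n+n^\alpha$ and
$\tilde K\subset\Lambda D$.

Call an index $i$ \emph{heavy at $s$} if $|Q_sz_i|^2\ge d_s/(8n)$ and
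$|b_i|\ge1/2$. By (\ref{mass}) and (\ref{tau}),
$\sum_i|Q_sz_i|^2\ge\frac34d_s$. The terms smaller than $d_s/(8n)$ contribute at
most $d_s/4$, and by Lemma \ref{extract}(i) no term exceeds $\Lambda^2d_s/n$.
By (\ref{bessel}), only $o(n)$ indices have $|b_i|<1/2$. So for each $s$, at
least $n/(3\Lambda^2)$ indices are heavy at $s$.

The indices which are heavy at fewer than $2^l$ values of $s$ account for at
most $2n\cdot2^l\le kn/(6\Lambda^2)$ heavy pairs $(i,s)$. Hence at least
$n/(6\Lambda^2)$ indices are heavy at $2^l$ or more values. By the pigeonhole
principle there are a set $\Sigma\subset\{1,\dots,k\}$ of size $2^l$ and a set
$A$ of at least $2^{-k}n/(6\Lambda^2)$ indices, each heavy at every
$s\in\Sigma$. Fix a bijection $\omega:\Sigma\to\{\pm1\}^l$.

Start with $A_1=\dots=A_l=A$, and go through $s\in\Sigma$ in increasing order.
At stage $s$ we shall keep at least a fraction $\frac12d_s^{-1/10}$ of each
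$A_j$. Since $\prod_{t<s}d_t\le d_s$, at the start of this stage
$\#A_j\ge\kappa nd_s^{-1/10}$, with $\kappa>0$ depending only on $\Lambda$. Let
$\nu_j$ be the law of $\omega_j(s)\,Q_sz_i/|Q_sz_i|$ for $i$ uniform in $A_j$.
By (\ref{bessel}),
$$\int zz^t\,d\nu_j\le\frac{8n}{d_s\,\#A_j}\,\Id\le d_s^{-1/2}\Id .$$
So Lemma \ref{test} gives $y_s\in Y_{d_s}$ such that, for every $j$, the
required fraction of the indices $i\in A_j$ satisfy
\begin{equation}\label{pattern}
\omega_j(s)\,\langle L_{d_s}y_s,z_i\rangle\ge c_1 .
\end{equation}
These are the indices we keep.

At the end $\#A_j\ge\frac\kappa2n^{4/5}\ge\sqrt n$, and (\ref{pattern}) holds for
all $j$, all $i\in A_j$ and all $s\in\Sigma$. Take $W$ from Lemma
\ref{extract}(ii). Every sign vector $(\xi_1,\dots,\xi_l)$ equals $\omega(s)$
for some $s$, and for that $s$,
$$h(W)\ge\langle L_{d_s}y_s,W\rangle\ge c_1\sqrt l>2\Lambda .$$
This contradicts the lemma.
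\end{proof}

\begin{proof}[Proof of Lemma \ref{extract}]
Since $h$ is a norm, both $h(\EE Rx)$ and $h(\EE\,\xi_iRx)$ are at most
$\EE\,h(Rx)\le\Lambda|x|$. This gives (i), on taking $x=b_i/|b_i|$ in the second
expression when $b_i\ne0$.

For (ii), put $\gamma_{ij}=\gamma_{ji}=\langle u_i,P_{i+1}\cdots P_{j-1}u_j\rangle$
for $i<j$. Apply the first identity of (\ref{tele}) to the sequence
$u_{i+1},\dots,u_m$ and the second to $u_1,\dots,u_{i-1}$. This gives
$\sum_{j\ne i}\gamma_{ij}^2\le2$. Also $\sum_j\langle b_i,b_j\rangle^2\le1$.
With $\eta=n^{-1/5}$, for each $i$ at most $3n^{2/5}$ indices $j\neq i$ violate
\begin{equation}\label{apart}
|\gamma_{ij}|\le\eta,\qquad|\langle b_i,b_j\rangle|\le\eta .
\end{equation}
As $l(1+3n^{2/5})<\sqrt n$, we can pick distinct $i_j\in A_j$, one at a time,
so that (\ref{apart}) holds for every pair of distinct elements of
$I=\{i_1,\dots,i_l\}$.

Let $R_I$ be the expectation of $R$ given $(\xi_i)_{i\in I}$. Expanding the
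product,
$$R_I=T+\sum_{\emptyset\ne J\subset I}\Big(\prod_{i\in J}\xi_i\Big)\,
\gamma_J\,a_{\min J}\,b_{\max J}^t ,$$
where $\gamma_J$ is the product of the $\gamma_{ij}$ over consecutive elements
of $J$, and $\gamma_J=1$ for singletons. By (\ref{apart}),
$\sum_{\#J\ge2}|\gamma_J|\le\sum_{j\ge2}\binom lj\eta^{j-1}\le l^2\eta$.

Take $x=l^{-1/2}\sum_{i\in I}b_i/|b_i|$. Then $\big||x|-1\big|\le\eta\log^3n$,
and for $i\in I$,
$$\big|\langle b_i,x\rangle-l^{-1/2}|b_i|\big|\le\eta\log^2n,\qquad
h(a_i)=\frac{h(z_i)}{|b_i|}\le\Lambda\log n .$$
Consequently
$$R_Ix=Tx+W+e,\qquad W=l^{-1/2}\sum_{i\in I}\xi_iz_i,\qquad
h(e)\le C\Lambda\eta\log^4n .$$
Since $K\supset D$ and $R$ is orthogonal, $h(Rx)\ge|x|$ and $\Lambda\ge1$. By
Jensen's inequality,
\begin{align*}
\Lambda|x|\ge\EE\max\{|x|,h(Rx)\}&\ge\EE\max\{|x|,h(R_Ix)\}\\
&\ge\EE\max\{1,h(Tx+W)\}-C\Lambda\eta\log^4n .
\end{align*}
The function $\max\{1,h\}$ is even and convex, and $W$ is symmetric. So deleting
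$Tx$ does not increase the last expectation. Since $\eta\log^4n=o(n^{-1/6})$,
(ii) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{test}]
Intersections of two half-spaces in $\RR^d$ form a class of VC dimension at most
$Cd$. By the Vapnik--Chervonenkis theorem \cite{VC}, the empirical measure of $N$
independent samples approximates the true measure on this class to within
$C\sqrt{(d\log N)/N}$, with probability at least $1/2$. Take $N=d^4$ standard
Gaussian samples. For large $d$ we obtain points $g_1,\dots,g_N$ of length at
most $2\sqrt d$ for which this error is at most $1/d$. Let
$Y_d=\{g_i/(2\sqrt d)\}_{i\le N}$.

The rest is a second moment computation of the kind used for typical marginals
\cite{S}. Let $g$ be a standard Gaussian vector and $p=d^{-1/10}$. Define $t$ by
$\PP\{\langle g,e_1\rangle>t\}=p$, so that $t\ge2c_0\sqrt{\log d}$ for a suitable
$c_0$. For $\nu=\nu_j$ set $Z(y)=\nu\{z:\langle y,z\rangle>t\}$. By the Hermite
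expansion, the indicators of $\{\langle g,z\rangle>t\}$ and
$\{\langle g,z'\rangle>t\}$ have covariance at most $p|\langle z,z'\rangle|$.
Thus
$$\EE(Z(g)-p)^2\le p\iint|\langle z,z'\rangle|\,d\nu\,d\nu\le pd^{-1/4}.$$
Both $Z$ and $Z^2$ are averages of indicators of sets in our class, so
$$\frac1N\sum_i(Z(g_i)-p)^2\le pd^{-1/4}+\frac3d .$$
The proportion of $i$ with $Z(g_i)<p/2$ is therefore at most
$4d^{-3/20}+12d^{-4/5}\le d^{-1/10}$. As $l<d^{1/10}$, some $g_i$ works for all
$l$ measures.
\end{proof}

\section{Fourth Step: Arbitrary Accuracy}

Finally we continue the process of Theorem \ref{two} to reach smaller values of
$\eps$. The spherical harmonics of \cite{K3} confine the error to a set of very
small measure, and a separate argument removes it from that set.

\begin{theorem}\label{fine}
For $n\ge2$ and $0<\eps<1/2$,
$$N(n,\eps)\le Cn\Big(1+\frac{\log(1/\eps)}{\log n}\Big).$$
\end{theorem}

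\begin{lemma}\label{peaks}
Let $n$ be large and $\eps\le1/n$. Let $\varphi\ge0$ be a $2$-Lipschitz function
on $S^{n-1}$ with $\int\varphi\,d\sigma\le\eps^{n/\log n}$ and
$s=\max\varphi\ge\eps$. Then some $2n$ symmetrizations reduce the maximum of
$\varphi$ to at most $34s/\sqrt n$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{fine}]
For bounded $n$ this is the bound of \cite{K3}, so let $n$ be large. By
monotonicity it suffices to reach accuracy $2\eps$ in $Cn\log(1/\eps)/\log n$
steps for every $\eps\le1/n$. Normalize $M^*(K)=1$. After applying Theorem
\ref{two}, the support function $h$ satisfies $|h-1|\le1$ on the sphere and is
$2$-Lipschitz. Later symmetrizations preserve both properties.

Expand $h-1=\sum_{k\ge1}f_k$ in spherical harmonics. The operator $S_U$
preserves degrees and annihilates the odd ones. By \cite[Section 3]{K3}, for
even $k$ and random $U$,
$$\EE\|S_Uf_k\|_2^2\le\beta_k\|f_k\|_2^2,\qquad
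\beta_k=\Big(\frac{k}{n-2+k}\Big)^{k/2}.$$
The numbers $\beta_k$ decrease, with $\beta_2=2/n$ and $\beta_n\le e^{-n/4}$. For
a harmonic $f$ of degree $k$, the ratio $\|f\|_\infty^2/\|f\|_2^2$ is at most
the dimension of the space of such harmonics. For $k\le n$ this dimension is at
most $(e(n+k)/k)^k\le\beta_k^{-6}$. Denote by primes the result of $t\geq6$
independent random bases. Then
$$\EE\Big\|\sum_{k\le n}f_k'\Big\|_\infty^2\le n\,(2/n)^{t-6},\qquad
\EE\Big\|\sum_{k>n}f_k'\Big\|_2^2\le e^{-nt/4}.$$
Take $t=\lceil C\log(1/\eps)/\log n\rceil$. By Markov's inequality the bases can
be chosen so that the first norm is at most $\eps$ and the second is at most
$\eps^{n/\log n}$.

Put $\varphi=(|h'-1|-\eps)_+$. This function is $2$-Lipschitz and satisfies
$$0\le\varphi\le1,\qquad\int\varphi\,d\sigma\le\eps^{n/\log n},\qquad
|h'-1|\le\eps+\varphi .$$
All of this persists when $h'$ and $\varphi$ undergo the same symmetrizations.
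After at most $C\log(1/\eps)/\log n$ applications of Lemma \ref{peaks} we have
$\max\varphi\le\eps$, as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{peaks}]
We use the following Brascamp--Lieb inequality of Barthe, Cordero-Erausquin,
Ledoux and Maurey \cite[Section 3.2]{BCLM}. Let $x_i$ be unit vectors and
$\kappa_i>0$, with $\sum_i\kappa_ix_ix_i^t\le\Id$. Then for functions
$\psi_i\ge0$ on the sphere,
$$\int_{SO(n)}\prod_i\psi_i(Ux_i)^{\kappa_i/2}\,dU\le
\prod_i\Big(\int\psi_i\,d\sigma\Big)^{\kappa_i/2}.$$

As in \cite{K2}, take orthonormal bases $\{e_i\}$ and $\{w_j\}$ with
$|\langle e_i,w_j\rangle|\le2/\sqrt n$, for instance the standard and the real
Fourier basis. Let $R$ be a random change of signs in the second basis, followed
by an independent one in the first. For unit vectors $x,y$,
$$\EE\langle Rx,y\rangle^2=\sum_{i,j}\langle x,w_j\rangle^2
\langle w_j,e_i\rangle^2\langle e_i,y\rangle^2\le\frac4n .$$
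So the inequality applies to the $4^n$ vectors $Rx$, with weights
$\frac n4\,4^{-n}$.

Symmetrize $\varphi$ with respect to $\{Ue_i\}$ and then $\{Uw_j\}$. The value of
the new function at $Ux$ is $\Phi(U,x)=\EE_R\,\varphi(URx)$. Put
$\lambda=\sqrt n\log(1/\eps)/s$. By convexity of the exponential,
$$\int e^{\lambda\varphi}d\sigma\le1+\frac{e^{\lambda s}}{s}\int\varphi\,d\sigma
\le1+\eps^{n/\log n-\sqrt n-1}\le2 .$$
Taking $\psi_i=e^{\lambda\varphi}$ gives
$\EE_U\exp(n\lambda\Phi(U,x)/8)\le2^{n/8}$. Hence, for each $x$,
$$\PP\{\Phi(U,x)\ge32s/\sqrt n\}\le2^n\eps^{4n}.$$
The sphere has an $\eps^2$-net with at most $(3/\eps^2)^n$ points, and
$(6\eps^2)^n<1$. So for some $U$ we have $\Phi(U,\cdot)<32s/\sqrt n$ on the whole
net. Since $\Phi(U,\cdot)$ is $2$-Lipschitz and $\eps^2\le s/n$, its maximum is at
most $34s/\sqrt n$.
\end{proof}

\end{document}
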